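\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\pp}{\mathop{{\prod}^{\pm}}}

\begin{document}

\title{The least monochromatic Pythagorean pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis, Klurman and Moreira proved that, however the positive integers are coloured with $r$ colours, some integer right triangle has both legs of the same colour. Recent work of Xiao implies that such legs can be found below a triple exponential of a power of $r$. We show that they can be found below $\exp(r^C)$, which is best possible apart from the value of the constant $C$. Equivalently, the chromatic number of the Pythagorean graph on $\{1,\dots,N\}$ lies between two powers of $\log N$.

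We also prove a density version, of the same strength, for sets of divisors. Both results come from an estimate for an arbitrary unimodular completely multiplicative function along the four forms $m$, $n$, $m+n$, $m-n$, when these are restricted to be essentially $(\log m)^{O(1)}$-smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Two positive integers $x,x'$ form a \emph{Pythagorean pair} if $x^2+x'^2$ is a square. Let $N(r)$ be the least $N$ such that every colouring of $\{1,\dots,N\}$ with $r$ colours contains a monochromatic Pythagorean pair. Our aim is to determine how fast $N(r)$ grows.

\subsection{Earlier bounds}
Erd\H{o}s and Graham asked whether every finite colouring of $\mathbb N$ contains a monochromatic Pythagorean triple (see \cite{Gr}). The corresponding question for pairs was put forward by Frantzikinakis and Host \cite{FH}, who answered it for equations such as $9x^2+16x'^2=z^2$ by studying the Gowers norms of multiplicative functions. The Pythagorean case was settled by Frantzikinakis, Klurman and Moreira \cite{FKM}. Their theorem shows that $N(r)$ is finite, but supplies no bound.

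The best quantitative result that we know of is due to Xiao \cite{Xi1,Xi2}. Let $D_M$ be the $(M-1)$st power of the product of the first $M$ primes, and let $\delta_M$ be the largest proportion of the divisors of $D_M$ that one can select without selecting a Pythagorean pair. Xiao proved that
\begin{equation}\label{Eq:Xiao}
\frac{\log\log\log M}{M}\ll \delta_M\ll \frac1{(\log\log M)^{1/1296}}.
\end{equation}
The upper bound implies that
\[
N(r)\le \exp\exp\exp\big(O(r^{1296})\big).
\]

\subsection{A singly exponential bound}
Our main result removes two of these three exponentials.

\begin{theorem}\label{Thm:Main}
There is an absolute constant $C$ such that $N(r)\le \exp(r^C)$ for all $r\ge2$.
\end{theorem}

The last exponential cannot be removed.

\begin{example}[Theorem \ref{Thm:Main} is best possible, apart from the value of $C$]\label{Exa1}
Since $2$ is not a square modulo $3$, the members of a Pythagorean pair are exactly divisible by different powers of $3$. Colouring each $n<3^r$ by the exponent of $3$ in $n$ therefore shows that $N(r)\ge 3^r$.
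\end{example}

Thus $\log\log N(r)\asymp\log r$. Put another way, the graph on $\{1,\dots,N\}$ whose edges are the Pythagorean pairs has chromatic number $\gg(\log N)^{1/C}$ and $\ll\log N$. Our constant $C$ is effective but very large, and we do not determine the correct exponent. Nor do we treat pairs consisting of a leg and a hypotenuse, for which a qualitative theorem is also proved in \cite{FKM}.

\subsection{Dense sets of divisors}
The odd numbers contain no Pythagorean pair, so a density version of Theorem \ref{Thm:Main} has to use a multiplicative notion of density. Let $\tau(D)$ denote the number of divisors of $D$.

\begin{theorem}\label{Thm:Density}
There is an absolute constant $C$ with the following property. For each $0<\delta\le\frac12$ there is a positive integer $D_0\le\exp(\delta^{-C})$ such that, if $D$ is any positive multiple of $D_0$, then every set of at least $\delta\tau(D)$ divisors of $D$ contains a Pythagorean pair.
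\end{theorem}

This too is best possible apart from the value of $C$, as one sees from the divisors of $D_0$ that are coprime to $3$. It improves the upper bound in \eqref{Eq:Xiao} by one logarithm, though it does not close the gap there.

\begin{corollary}\label{Cor:Box}
We have $\delta_M\ll(\log M)^{-c}$ for some absolute constant $c>0$.
\end{corollary}

\subsection{Multiplicative functions at Pythagorean ratios}
If $m>n\ge1$ and
\[
\frac{x'}{x}=\rho(m,n):=\frac{2mn}{m^2-n^2},
\]
then $x,x'$ is a Pythagorean pair. Let $\mathcal M$ be the group of completely multiplicative functions with values on the unit circle, extended to the positive rationals. We will deduce the results above from the following.

\begin{theorem}\label{Thm:Positive}
There is an absolute constant $C$ with the following property. For every $L\ge2$ there are a positive integer $P\le\exp(L^C)$ and a probability measure $\nu$ on the pairs of integers $1\le n<m\le\exp(L^C)$ such that
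\begin{enumerate}[\rm(i)]
\item if $\nu(m,n)>0$ then every prime factor of $2mn(m^2-n^2)$ divides $P$;
\item $\displaystyle \re\sum_{m,n}\nu(m,n)f(\rho(m,n))\ge-\frac1L$ for all $f\in\mathcal M$.
\end{enumerate}
\end{theorem}

The reduction to multiplicative functions is that of \cite{FH}, and one-sided inequalities like (ii) have been used to prove recurrence since Kamae and Mend\`es France \cite{KMF}. To obtain (ii) we use two ideas from \cite{FKM}: we take $n$ to be a multiple of a highly divisible number, over which we then average, and we insert a weight to deal with the functions $n^{it}$.

Condition (i) is what gives a single exponential. Because of Example \ref{Exa1}, $m$ has to be exponentially large. If all primes up to that size occurred, then a set of integers that is nearly invariant under our ratios would be doubly exponentially large. So we must work with $m$ and $n$ for which $m$, $n$, $m+n$ and $m-n$ are all composed from a list of only $(\log m)^{O(1)}$ primes.

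\subsection{Four linear forms in very smooth numbers}
The $(\log X)^{O(1)}$-smooth numbers up to $X$ have density only $X^{-\ep}$. Solutions to $a+b=c$ in such numbers were counted by Lagarias and Soundararajan \cite{LS} under the Generalized Riemann Hypothesis, and by Harper \cite{Ha} unconditionally. Our four forms are governed by the Gowers $U^3$-norm rather than by exponential sums. Matthiesen and Wang \cite{MW} counted smooth values of general systems of linear forms, but for much larger smoothness parameters. We have three difficulties to overcome.

On the minor arcs we need to save a power of $X$ in the $U^3$-norm. For multiplicative functions on all integers this is impossible even for exponential sums, because of the large primes, as Montgomery and Vaughan \cite{MV} observed. Smooth numbers have no large prime factors, and can be factored at will. We exploit this in Lemma \ref{Lem:Quadratic}, which bounds the $U^3$-norm of a Dirichlet convolution without using the inverse theorem. Its proof combines Gowers's study of additive quadruples \cite{Go} with the bilinear structure that underlies K\'atai's criterion \cite{Ka}. Frequencies are compared around cycles in a similar spirit by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}.

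The major arcs then extend up to a power of $X$. There the large sieve shows that $f$ correlates with few characters, and Weil's bound shows that those of large conductor contribute little.

Finally, we do not know that our few small primes can tell two characters of moderate conductor apart, and so $f$ might imitate several of them at once. This would spoil (ii). We therefore multiply each smooth number by some large auxiliary factors, drawn from short random lists which do separate these characters (compare Alon and Roichman \cite{AR}). As a result we need no information about zeros of $L$-functions.

\section{Deducing the results in the introduction}

\begin{proof}[Proof of Theorem \ref{Thm:Density}, assuming Theorem \ref{Thm:Positive}]
Apply Theorem \ref{Thm:Positive} with $L=4/\delta$. There is an integer $E\le L^{O(1)}$ such that $\sum_p|v_p(\rho(m,n))|\le E/L$ on the support of $\nu$, where $v_p$ is the $p$-adic valuation. Put $D_0=P^E$. Let $\mathcal D$ be the set of divisors of a multiple $D$ of $D_0$. If $\rho=\rho(m,n)$ with $\nu(m,n)>0$, then by (i) there are at most $\tau(D)/L$ elements $x\in\mathcal D$ with $\rho x\notin\mathcal D$, and likewise for $\rho^{-1}$.

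Suppose that $\mathcal S\subset\mathcal D$ has $\alpha\tau(D)>0$ elements and contains no Pythagorean pair, and let $g=\one_{\mathcal S}-\alpha\one_{\mathcal D}$. For each such $\rho$ we have
\[
\sum_{x\in\mathbb Q_{>0}}g(x)g(\rho x)\le\Big(-2\alpha\Big(\alpha-\frac1L\Big)+\alpha^2\Big)\tau(D)=\Big(\frac{2\alpha}L-\alpha^2\Big)\tau(D).
\]
On the other hand, by Parseval's identity on the compact group $\mathcal M$ and by (ii), the $\nu$-average of the left-hand side is
\[
\int_{\mathcal M}\Big|\sum_xg(x)f(x)\Big|^2\re\sum_{m,n}\nu(m,n)f(\rho(m,n))\,df\ge-\frac1L\sum_xg(x)^2\ge-\frac{\alpha}{L}\tau(D).
\]
Hence $\alpha\le3/L<\delta$.
\end{proof}

Theorem \ref{Thm:Main} follows on taking $\delta=1/r$ and the most popular colour among the divisors of $D_0$. Corollary \ref{Cor:Box} follows on taking $\delta=(\log M)^{-1/C}$, since every positive integer up to $M$ divides $D_M$.

\section{A measure on smooth Pythagorean ratios}

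\subsection{Notation and parameters}
We fix a sufficiently small absolute constant $\ep>0$. Implied constants may depend on $\ep$, except for those in exponents of the form $O(\ep)$. They never depend on $f\in\mathcal M$. We assume that $L$ is a sufficiently large multiple of $10$, and we put $\gamma=10^{-4}$ and
\begin{gather*}
w=L^{1/\gamma},\qquad W=2\prod_{p\le w}p,\qquad R_0=\exp(w^3),\qquad Z=\exp(w^4),\\
l=w^6,\qquad K=w^{18},\qquad k=w^{20}.
\end{gather*}
Note that $W^L\le\exp(w^2)$. Given $m$ and $n$, and complex numbers $z_1,\dots,z_4$, we write
\[
(n_1,n_2,n_3,n_4)=(m,\,n,\,m+n,\,m-n)\qquad\text{and}\qquad \pp z_i=z_1z_2\overline{z_3z_4}.
\]
By a \emph{character} $\psi=(\chi,t)$ we mean a function $\psi(n)=\chi(n)n^{it}$, where $t\in\mathbb R$ and $\chi$ is a primitive Dirichlet character. If $\chi$ has conductor $q^*$ then $\psi$ has \emph{level} $\max(q^*,|t|)$.

Functions on $\mathbb Z$ are taken to vanish at non-integers. For finitely supported $g:\mathbb Z\to\mathbb C$ we put $\widehat g(\xi)=\sum_ng(n)e(-n\xi)$, where $e(x)=\exp(2\pi ix)$, and
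\[
\Delta_jg(n)=g(n)\overline{g(n+j)},\qquad \|g\|_{U^3}^8=\sum_{j\in\mathbb Z}\int_0^1|\widehat{\Delta_jg}(\xi)|^4\,d\xi.
\]
This norm is unchanged if $g(n)$ is replaced by $g(n/b)$ with $b\in\mathbb N$, or by $g(n)e(n\xi)$. We write $\|\cdot\|_{U^3(\mathbb Z/q\mathbb Z)}$ for the usual normalized Gowers norm on $\mathbb Z/q\mathbb Z$.

Lastly, we fix a smooth even function $\kappa\ge0$, supported in $[-1,1]$, such that $\widetilde\kappa(t):=\int\kappa(\theta)e^{it\theta}\,d\theta$ is non-negative and $\widetilde\kappa(0)=1$.

\subsection{Auxiliary results}
We use two forms of the generalized von Neumann inequality, each proved by three applications of the Cauchy--Schwarz inequality (see \cite{Go,GT}). If $g_1,\dots,g_4$ are supported in $[1,M]$ then, for each $j$,
\begin{equation}\label{Eq:vN}
\sum_{m,n}\prod_{i=1}^4g_i(n_i)\ll M^{3/2}\|g_j\|_{U^3}\prod_{i\ne j}\|g_i\|_\infty.
\end{equation}
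If instead they are $1$-bounded functions on $\mathbb Z/q\mathbb Z$ then
\begin{equation}\label{Eq:vNq}
\Big|\sum_{m,n\bmod q}\prod_{i=1}^4g_i(n_i)\Big|\le q^2\|g_1\|_{U^3(\mathbb Z/q\mathbb Z)}.
\end{equation}
This holds for even $q$ as well, since the shifts $(1,0)$, $(1,-1)$ and $(1,1)$ of $(m,n)$, which fix $n_2$, $n_3$ and $n_4$ respectively, each increase $n_1$ by $1$.

A set of characters is \emph{well spaced} if $|t-t'|\ge1$ for any two distinct members $(\chi,t)$, $(\chi,t')$. For a well spaced set of characters of level at most $U$, the hybrid large sieve \cite[Chapter 7]{Mo} gives
\begin{equation}\label{Eq:LS}
\sum_\psi\Big|\sum_{n\le M}\alpha_n\overline\psi(n)\Big|^2\ll(U^3+M)(\log2M)^2\sum_{n\le M}|\alpha_n|^2.
\end{equation}
If $(a,q)=1$, $q\le M^2$ and $|\xi-a/q|\le q^{-2}$, then Vinogradov's bilinear estimate (see \cite[Chapter 13]{IK}) states that, uniformly in $x$,
\begin{equation}\label{Eq:TypeII}
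\sum_{\substack{m,n\le M\\ mn\le x}}\alpha_m\beta_ne(\xi mn)\ll\|\alpha\|_2\|\beta\|_2\Big(\frac{M^2}q+M+q\Big)^{1/2}(\log2M)^2.
\end{equation}
The triangle inequality of Granville and Soundararajan \cite{GS} implies that
\begin{equation}\label{Eq:Triangle}
1-|\ex\, z\overline{z'}|\le2(1-|\ex\, z|)+2(1-|\ex\, z'|)
\end{equation}
for any random variables $z,z'$ with values in the closed unit disc.

If $\chi$ is primitive of conductor $q^*$ and $q=q^*s$, we define
\[
G(n;\chi,q)=\sum_{\substack{a\bmod q\\(a,q)=1}}\overline\chi(a)e\Big(\frac{an}q\Big).
\]
Detecting the condition $(a,s)=1$ by M\"obius inversion gives
\begin{equation}\label{Eq:Gauss}
G(n;\chi,q)=G(1;\chi,q^*)\sum_{d\mid(n,s)}d\,\mu(s/d)\overline\chi(s/d)\chi(n/d),\qquad|G(1;\chi,q^*)|=\sqrt{q^*}.
\end{equation}
By orthogonality, Ramanujan's sum satisfies
\begin{equation}\label{Eq:Ramanujan}
c_q(n-u)=\frac1{\phi(q)}\sum_{\chi}G(n;\chi,q)\overline{G(u;\chi,q)},
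\end{equation}
where $\chi$ runs over the primitive characters whose conductor divides $q$.

\begin{lemma}\label{Lem:CharU3}
If $\chi$ is primitive modulo $q$ then $\|\chi\|_{U^3(\mathbb Z/q\mathbb Z)}\ll q^{-1/70}$.
\end{lemma}

\begin{proof}
Burgess \cite[Lemma 7]{Bu} (see also \cite[Section 3]{JKL}) deduced from Weil's bound that, for every $q$ and for distinct integers $m_1,\dots,m_4$,
\[
\Big|\sum_{x\bmod q}\pp\chi(x+m_i)\Big|\le\tau(q)^3q^{1/2}\max_i\Big(q,\prod_{j\ne i}(m_i-m_j)\Big).
\]
Take $(m_1,\dots,m_4)=(0,h+h',h,h')$. For all but a proportion $O(\tau(q)q^{-1/8})$ of the pairs $h,h'$ modulo $q$, each of $h,h',h\pm h'$ has greatest common divisor at most $q^{1/8}$ with $q$. For these pairs the sum is at most $\tau(q)^3q^{7/8}$. The eighth power of the norm is $q^{-2}$ times the mean square of these sums, and so is $\ll q^{-1/8+o(1)}$.
\end{proof}

\subsection{A random smooth number}
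By Chebyshev's estimates and the pigeonhole principle, there is $y\in[k^{4/\ep},2k^{4/\ep}]$ for which the interval $(y,y+y/k]$ contains $k$ disjoint sets $\mathcal A_1,\dots,\mathcal A_k$, each consisting of at least $y^{1-\ep}$ primes. Choose $p_j\in\mathcal A_j$ uniformly and independently. With $k_0=k/10^6$, put
\[
\su=p_1\cdots p_k,\qquad \sa=p_1\cdots p_{k_0},\qquad\su'=\su/\sa,
\]
and
\[
X=y^k,\qquad A=y^{k_0},\qquad Y=X/A,\qquad R=A^{25}=X^{1/40000}.
\]
Then $\su/X$, $\sa/A$ and $\su'/Y$ lie in $(1,3]$. Moreover
\begin{equation}\label{Eq:Flat}
\pr(d\mid\su)\le d^{-1+2\ep}\quad\text{for all }d\ge1.
\end{equation}

Given $f\in\mathcal M$ and a character $\psi$, let $\lambda(\psi)$ be the $(k/5)$th smallest of the $k$ numbers $|\ex f(p_j)\overline\psi(p_j)|$, and put
\[
\omega(\psi)=\lambda(\psi)^{k/20}.
\]
We call $\psi$ \emph{exceptional} if $|\ex\,\psi(p_j)|\ge\frac13$ for at least $k/2$ values of $j$. This last notion does not depend on $f$.

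\begin{lemma}\label{Lem:LargeValues}
Let $y\le U\le X^{1/1000}$.
\begin{enumerate}[\rm(a)]
\item For any well spaced set of characters of level at most $U$ we have $\sum_\psi\omega(\psi)\ll U^{8\ep}$.
\item The exceptional characters of level at most $U$ have $O(U^{9\ep})$ different conductors.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\lceil3\log U/\log y\rceil$, so that $U^3\le y^h\le U^4$ and $h\le k/250$. For each set $\mathcal J$ of $h$ indices, the product $\prod_{j\in\mathcal J}p_j$ is at most $3y^h$ and takes each value with probability at most $y^{-(1-\ep)h}$. Therefore \eqref{Eq:LS} gives
\[
\sum_\psi\sum_{|\mathcal J|=h}\prod_{j\in\mathcal J}|\ex f(p_j)\overline\psi(p_j)|^2\ll k^hy^{\ep h}(h\log y)^2\ll y^{2\ep h}\le U^{8\ep}.
\]
The sum over $\mathcal J$ is at least $\lambda(\psi)^{2h}\ge\omega(\psi)$, which proves (a). If $f=1$ and $\psi$ is exceptional then it is at least $9^{-h}\ge U^{-\ep}$. Choosing one exceptional character for each conductor proves (b).
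\end{proof}

\begin{lemma}\label{Lem:Coefficient}
Let $\psi=(\chi,t)$ have conductor $q^*$, let $q=q^*s$ and $b\in\mathbb N$, and let $\vartheta$ be a $1$-bounded function. If $q\le X^{1/20}$ then
\[
\ex\Big(\vartheta(\sa)f(\su)\su^{-it}\,\overline{G(b\su;\chi,q)}\Big)\ll\sqrt{q^*}\,s^{3\ep}(s,b)\,\omega(\psi)^2.
\]
Without the factor $\omega(\psi)^2$ this holds for all $q$. Both statements remain true with $\su'$ in place of $\su$.
\end{lemma}

\begin{proof}
We insert \eqref{Eq:Gauss}. For $d\mid s$ put $d'=d/(d,b)$. Then $d\mid b\su$ if and only if $d'\mid\su$, and in that case $\chi(b\su/d)=\chi(b/(d,b))\chi(\su/d')$. If the event $d'\mid\su$ is possible at all, it consists of prescribing at most $\log q/\log y$ of the primes $p_j$. By independence, the term $d$ contributes at most
\[
\sqrt{q^*}\,d\,\pr(d'\mid\su)\prod_j|\ex f(p_j)\overline\psi(p_j)|,
\]
where the product is over those $j>k_0$ for which $p_j$ is not prescribed. By \eqref{Eq:Flat} we have $d\,\pr(d'\mid\su)\le(s,b)s^{2\ep}$. If $q\le X^{1/20}$ then at most $k/10$ indices are missing from the product, so at least $k/10$ of its factors are $\le\lambda(\psi)$. Summing over $d\mid s$ gives the result. The proof for $\su'$ is the same.
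\end{proof}

\subsection{The auxiliary factors}

\begin{lemma}\label{Lem:Lists}
There are $Kl$ pairwise coprime integers in $(Z,2Z]$, free of prime factors $\le R_0$ and arranged in lists $\mathcal B_1,\dots,\mathcal B_l$ of length $K$, with the following properties.
\begin{enumerate}[\rm(a)]
\item If $\psi=(\chi,t)$ and $\psi'=(\chi',t')$ have level at most $R_0$ then, for each $j$,
\[
1-\Big|\frac1K\sum_{b\in\mathcal B_j}\psi(b)\overline{\psi'}(b)\Big|\gg\begin{cases}1&\text{if }\chi\ne\chi',\\ \min(1,|t-t'|^2)&\text{if }\chi=\chi'.\end{cases}
\]
\item Let $\Pi$ be the product of these $Kl$ integers. If $U=2^hR_0\le X^{1/1000}$ for some integer $h\ge0$, and $d$ is the conductor of an exceptional character of level at most $U$, then $(d,\Pi)\le U^{20\ep}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the entries independently and uniformly from the integers $b\in(Z,2Z]$ that have no prime factor $\le R_0$. We show that each requirement is met with probability $1-o(1)$ as $L\to\infty$.

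Since $\log Z/\log R_0\to\infty$, the fundamental lemma of the sieve (see \cite[Chapter 6]{IK}) applies. It shows that the number of such $b$ in a reduced class modulo $d$, and in a subinterval of length $Z'\ge Z/R_0^3$, is
\[
(1+o(1))\frac{Z'}{\phi(d)}\prod_{p\le R_0}\Big(1-\frac1p\Big),
\]
uniformly for $d\le R_0^2$ composed of primes $\le R_0$. Therefore
\[
\ex\,\chi(b)\overline{\chi'}(b)(b/Z)^{it}=\one_{\chi=\chi'}\int_1^2x^{it}\,dx+o(1)
\]
uniformly for conductors at most $R_0$ and $|t|\le2R_0$. By Hoeffding's inequality, the average over a given list differs from this expectation by more than $1/w$ with probability $\ll\exp(-w^{15})$. The averages are $1$-Lipschitz in $t$, so a union bound over $R_0^{O(1)}$ events shows that, with probability $1-o(1)$, the same formula holds uniformly for every list. This gives (a) unless $\chi=\chi'$ and $|t-t'|\le1$. Similarly we may assume that each list has at least $K/5$ entries in each of $(Z,\frac54Z]$ and $(\frac74Z,2Z]$. The remaining case of (a) then follows from
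\[
1-\Big|\frac1K\sum_{b\in\mathcal B_j}b^{it}\Big|^2=\frac1{K^2}\sum_{b,b'\in\mathcal B_j}\Big(1-\cos\Big(t\log\frac b{b'}\Big)\Big)\gg t^2\qquad(|t|\le1).
\]

Next, $\pr(d\mid b)\ll(\log R_0)/d$ for all $d$. So two given entries have a common factor with probability $\ll(\log R_0)^2/R_0$, and the entries are pairwise coprime with probability $1-o(1)$. Also, for $d\le X$,
\[
\ex\,(d,b)^{1/2}\le1+O\bigg(\log R_0\Big(\prod_{p\mid d,\ p>R_0}(1-p^{-1/2})^{-1}-1\Big)\bigg)=1+O(R_0^{-1/3}).
\]
Hence $\ex\,(d,\Pi)^{1/2}\le2$, and $(d,\Pi)>U^{20\ep}$ with probability at most $2U^{-10\ep}$. By Lemma \ref{Lem:LargeValues}(b), property (b) fails with probability $O(R_0^{-\ep})$.
\end{proof}

We fix such lists. Since $\Pi$ has $w^{O(1)}$ prime factors, all exceeding $R_0$, we have
\begin{equation}\label{Eq:SumS}
\sum_{s\ge1}\frac{(s,\Pi)}{s^{9/5}}\ll\sum_{d\mid\Pi}d^{-4/5}\ll1.
\end{equation}

\subsection{The measure: Proof of Theorem \ref{Thm:Positive}}
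For $0<z<1$ let $\theta(z)=\log\frac{2z}{1-z^2}$ and $\sigma(z)=\kappa(\theta(z))\theta'(z)$. Thus $\sigma$ is smooth, non-negative and compactly supported in $(0,1)$. Define
\[
\Omega(m,n)=\frac{n_1n_2n_3n_4}{m^2}\,\sigma\Big(\frac nm\Big)
\]
for $m>n>0$, and $\Omega(m,n)=0$ otherwise. For $\mathbf b\in\mathbb N^4$ we put
\[
S_{\mathbf b}(f)=\sum_{m,n}\Omega(m,n)\prod_{i=1}^4\pr(b_i\su=n_i)\cdot f\Big(\frac{n_1n_2}{n_3n_4}\Big).
\]
Let $1\le v<L$ be an integer, and put $Q=W^v/2$, a multiple of every prime $p\le w$. Independently for each $j\le l$, choose uniformly an ordered quadruple $(b_{j,1},\dots,b_{j,4})$ of \emph{distinct} members of $\mathcal B_j$. Let
\begin{equation}\label{Eq:b}
b_i'=\prod_{j\le l}b_{j,i},\qquad\mathbf b=(b_1',\,Qb_2',\,b_3',\,b_4').
\end{equation}
Note that $b_1'b_2'b_3'b_4'\mid\Pi$, and that $b_i\le B:=\exp(w^{11})\le X^\ep$. Averaging over this choice, we define
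\[
\Lambda_v(f)=f(2)\,\ex_{\mathbf b}S_{\mathbf b}(f).
\]
This is a combination of the values $f(\rho(m,n))$ with non-negative coefficients that do not depend on $f$. The rest of the paper is devoted to the following estimate.

\begin{proposition}\label{Pro:Main}
For each $f\in\mathcal M$ there are a real number $\alpha_f$ with $0\le\alpha_f\ll1$ and a complex number $z_f$ with $|z_f|=1$ such that
\[
\Lambda_v(f)=\Big(\frac W{\phi(W)}\Big)^2l^{-3/2}\Big(\alpha_fz_f^v+O\Big(\frac1L\Big)\Big)\qquad\text{for all }1\le v<L.
\]
When $f=1$ we may take $z_f=1$ and $\alpha_f\gg1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm:Positive}]
Let $\Lambda(f)=\sum_{1\le v<L}(1-v/L)\Lambda_v(f)$, and let $\nu(m,n)$ be the total weight that it gives to $(m,n)$, divided by $\Lambda(1)$. Since the Fej\'er kernel is non-negative,
\[
\re\sum_{1\le v<L}\Big(1-\frac vL\Big)z^v\ge-\frac12\qquad(|z|=1),
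\]
while the sum equals $(L-1)/2$ at $z=1$. So Proposition \ref{Pro:Main} gives $\Lambda(1)>0$ and $\re\Lambda(f)/\Lambda(1)\ge-O(1/L)$.

On the support of $\nu$ we have $m\le3BX$, and every prime factor of $2n_1n_2n_3n_4$ divides $P:=\Pi\prod_{p\le2y}p$. Both $\log(3BX)$ and $\log P$ are at most $L^{O(1)}$. The theorem follows, for all $L\ge2$, on replacing $L$ by a suitable constant multiple of $\lceil L\rceil$.
\end{proof}

\section{Linear forms in smooth numbers: The minor arcs}

\subsection{The $U^3$-norm of a Dirichlet convolution}
In the next lemma $A$, $Y$ and $X$ are arbitrary.

\begin{lemma}\label{Lem:Quadratic}
Let $Y\ge A\ge2$ and $X=AY$. Suppose that $h$ is supported in $[1,Y]$, that $g(n)=\sum_{1\le a\le A}c(a)h(n/a)$, and that $c$, $h$ and $g$ are $1$-bounded. If $\|\widehat h\|_\infty\le YA^{-5}$ then
\[
\|g\|_{U^3}\ll X^{1/2}A^{-1/192}.
\]
\end{lemma}

\begin{proof}
Write $\|g\|_{U^3}=\delta X^{1/2}$ and $\eta=\delta^{16}/20$. We suppose that $A\eta^{12}$ exceeds a large absolute constant, and derive a contradiction.

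By Parseval's identity, $\int_0^1|\widehat{\Delta_xg}|^4\le X^2\|\widehat{\Delta_xg}\|_\infty$. So there is a function $\zeta:\mathbb Z\to\mathbb R/\mathbb Z$ for which
\[
\sum_{|x|<X}\Big|\sum_ng(n)\overline{g(n+x)}e(n\zeta(x))\Big|\ge\delta^8X^2.
\]
We expand the factor $g(n)$ and change variables. For suitable $1$-bounded $\epsilon(a,x)$, vanishing for $|x|\ge X$, this gives
\[
\sum_{a\le A}\sum_n\overline{g(n)}\sum_mh(m)\epsilon(a,n-am)e\big(am\zeta(n-am)\big)\ge\delta^8X^2.
\]
Apply the Cauchy--Schwarz inequality in $a$ and $n$, and extend the sum over $n$ to $\mathbb Z$. Call the two copies of the inner variable $m$ and $m+j$, and put $x=n-am$. With $T_j(\xi):=\sum_m\Delta_jh(m)e(m\xi)$ we obtain
\[
\sum_{|j|<Y}\sum_{a\le A}\sum_{|x|<X}\big|T_j\big(a(\zeta(x)-\zeta(x-aj))\big)\big|\ge\delta^{16}AXY^2.
\]
There are at most $9AXY$ terms, each at most $Y$. Hence there are $\gg\eta Y$ non-zero $j$ for each of which the summand is at least $\eta Y$ for $\gg\eta AX$ pairs $(a,x)$.

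Fix such a $j$. By the large sieve, a maximal $1/Y$-separated set of points at which $|T_j|\ge\eta Y$ has $O(\eta^{-2})$ elements. So there is $\xi_j$ with $|T_j(\xi_j)|\ge\eta Y$ such that
\begin{equation}\label{Eq:Edge}
\big\|a(\zeta(x)-\zeta(x-aj))-\xi_j\big\|\le1/Y
\end{equation}
for $\gg\eta^3AX$ pairs $(a,x)$, where $\|\cdot\|$ is the distance to the nearest integer. Regard each of these pairs as an edge from $x$ to $x-aj$ in a bipartite graph with $O(X)$ vertices. By the Cauchy--Schwarz inequality, there are $\gg\eta^6A^2X$ ordered pairs of edges with a common right endpoint. Their left endpoints $x,x'$ differ by $j$ times an integer of size less than $A$, so there are $O(AX)$ possibilities for $(x,x')$. By the Cauchy--Schwarz inequality again, there are $\gg\eta^{12}A^3X$ quadruples of edges $(a_1,x),(a_2,x'),(a_3,x),(a_4,x')$ with
\[
x-a_1j=x'-a_2j\qquad\text{and}\qquad x-a_3j=x'-a_4j.
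\]
Only $O(A^2X)$ of them have $a_1\in\{a_2,a_3\}$, so we may select one that does not.

Let $\theta_1,\dots,\theta_4$ be the differences of $\zeta$ along these four edges, so that $\theta_1-\theta_2-\theta_3+\theta_4=0$. Multiplying by $a_1a_2a_3a_4$ and using \eqref{Eq:Edge}, we find that $\|d\xi_j\|\le4A^3/Y$, where
\[
d=a_1a_2a_3a_4\Big(\frac1{a_1}-\frac1{a_2}-\frac1{a_3}+\frac1{a_4}\Big)=(a_1+a_4)(a_2-a_1)(a_3-a_1).
\]
Here we used that $a_1+a_4=a_2+a_3$. In particular $1\le|d|\le2A^3$.

It follows that all the $\xi_j$ lie in a union of $O(A^6/\eta)$ arcs of length $\eta/(20Y)$. Since $|T_j'|\le2\pi Y^2$, there is a single $\xi$ such that $|T_j(\xi)|\ge\eta Y/2$ for $\gg\eta^2YA^{-6}$ values of $j$. But then
\[
\eta^4Y^3A^{-6}\ll\sum_j|T_j(\xi)|^2=\int_0^1|\widehat h(\beta-\xi)|^2|\widehat h(\beta)|^2\,d\beta\le Y^3A^{-10},
\]
so that $A\eta\ll1$. This is the desired contradiction.
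\end{proof}

\subsection{The major arc approximation}
We return to the notation of the previous section, and put
\[
F(n)=f(n)\pr(\su=n),\qquad F_0(n)=f(n)\pr(\su'=n),
\]
so that $F(n)=\ex f(\sa)F_0(n/\sa)$. We approximate these functions by truncated Ramanujan expansions, as Heath-Brown \cite{HB} did for the primes. Let
\begin{equation}\label{Eq:KappaR}
\kappa_R(\theta)=R\kappa(R\theta)=\frac1{2\pi}\int_{\mathbb R}\widetilde\kappa(t/R)e^{it\theta}\,dt,
\end{equation}
and for $n\ge1$ define
\[
H_0(n)=\frac1n\,\ex\Big(f(\su')\kappa_R\Big(\log\frac n{\su'}\Big)\sum_{q\le R}c_q(n-\su')\Big),\qquad H(n)=\ex f(\sa)H_0(n/\sa).
\]
Then $F_0,H_0$ are supported in $[Y/2,4Y]$, and $F,H$ are supported in $[X/2,4X]$.

\begin{proposition}\label{Pro:Minor}
We have $\|F\|_\infty+\|H\|_\infty\ll X^{-1+O(\ep)}$ and
\[
\|F-H\|_{U^3}\ll X^{-1/2+O(\ep)}A^{-1/192}.
\]
\end{proposition}

\begin{proof}
Clearly $|F_0|\le Y^{-1+\ep}$. To bound $H_0(n)$ we insert \eqref{Eq:Ramanujan} and \eqref{Eq:KappaR}. The range $|t|>R^2$ is negligible, by the rapid decay of $\widetilde\kappa$. By \eqref{Eq:Gauss} we have $|G(n;\chi,q^*s)|\le\sqrt{q^*}\,\tau(n)(n,s)$. Hence Lemmas \ref{Lem:Coefficient} and \ref{Lem:LargeValues}(a) give
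\[
H_0(n)\ll\frac{X^{O(\ep)}}Y\bigg(1+\sum_{s\le R}\frac{(n,s)}s\sum_{\chi:\ q^*\le R}\int_{-R^2}^{R^2}\omega(\chi,t)\,dt\bigg)\ll\frac{X^{O(\ep)}}Y.
\]
Since $\pr(\sa=a)\le A^{-1+\ep}$, the first assertion follows from the divisor bound.

We next show that
\begin{equation}\label{Eq:Linear}
\|\widehat{F_0}-\widehat{H_0}\|_\infty\ll X^\ep R^{-1/4}.
\end{equation}
By Poisson summation,
\[
\widehat{H_0}(\xi)=\sum_\alpha\ex\Big(f(\su')e(-\xi\su')\Psi\big(\su'(\xi-\alpha)\big)\Big),\qquad\Psi(x):=\int\kappa(\theta)e\big(x(1-e^{\theta/R})\big)\,d\theta,
\]
where $\alpha$ runs over all rationals with denominator at most $R$. We have $\Psi(x)=1+O(|x|/R)$, and integration by parts gives $|\Psi(x)|+|x\Psi'(x)|\ll_j(1+|x|/R)^{-j}$ for all $j$. The $\alpha$ are $R^{-2}$-separated. So, if $\alpha$ now denotes one that is nearest to $\xi$,
\[
\widehat{F_0}(\xi)-\widehat{H_0}(\xi)=\ex\Big(f(\su')e(-\xi\su')\big(1-\Psi(\su'(\xi-\alpha))\big)\Big)+O(1/X).
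\]
Choose $a/q$ in lowest terms with $q\le Y/\sqrt R$ and $|\xi-a/q|\le\sqrt R/(qY)$. If $q\le\sqrt R$ then $\alpha=a/q$, and the right-hand side is $O(R^{-1/2})$. Otherwise we remove the factor $1-\Psi$ by partial summation, and split the primes of $\su'$ into two halves. Then \eqref{Eq:TypeII}, with $M=3\sqrt Y$, gives the bound
\[
\ll Y^{(\ep-1)/2}\big(YR^{-1/2}\big)^{1/2}(\log Y)^2.
\]
This proves \eqref{Eq:Linear}.

Now apply Lemma \ref{Lem:Quadratic}, with $3A$ and $4Y$ in place of $A$ and $Y$, to
\[
h=YX^{-C\ep}(F_0-H_0),\qquad c(a)=AX^{-C\ep}f(a)\pr(\sa=a),\qquad g=X^{1-2C\ep}(F-H),
\]
where $C$ is a large constant independent of $\ep$. These functions are $1$-bounded, and the hypothesis on $\widehat h$ follows from \eqref{Eq:Linear} since $R=A^{25}$.
\end{proof}

\begin{corollary}\label{Cor:Replace}
If $b_1,\dots,b_4\le B$ then
\[
S_{\mathbf b}(f)=\sum_{m,n}\Omega(m,n)\pp f(b_i)H(n_i/b_i)+O(X^{-\ep}).
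\]
\end{corollary}

\begin{proof}
With $F$ in place of $H$ this is an identity. We replace the four copies of $F$ by $H$ one at a time. In all the sums that arise we have $m/(b_1X)\in[\frac12,4]$, and in this range
\[
\Omega(m,n)=(b_1X)^2\,\Omega_1\Big(\frac m{b_1X},\frac n{b_1X}\Big)
\]
for a fixed smooth, compactly supported function $\Omega_1$. Fourier inversion writes $\Omega_1$ as an absolutely convergent integral of linear phases, which we absorb into the first two functions. By \eqref{Eq:vN} and Proposition \ref{Pro:Minor}, each replacement costs
\[
\ll(BX)^{7/2}X^{-7/2+O(\ep)}A^{-1/192}\ll X^{-\ep},
\]
as $B\le X^\ep$, $A=X^{1/10^6}$ and $\ep$ is sufficiently small.
\end{proof}

\section{Linear forms in smooth numbers: The major arcs}

\subsection{Expansion in characters}
For $d\in\mathbb N$ and $x\in\mathbb Z$, the sum of $e(\xi x)$ over those $\xi\in\mathbb Q/\mathbb Z$ for which $d\xi$ has denominator at most $R$ equals $d\,\one_{d\mid x}\sum_{q\le R}c_q(x/d)$. Taking $d=b\sa$ and $x=n-b\su$, we deduce that
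\[
f(b)H(n/b)=\frac1n\,\ex\bigg(f(b\su)\kappa_R\Big(\log\frac n{b\su}\Big)\sum_{q:\ q/(q,b\sa)\le R}c_q(n-b\su)\bigg).
\]
If $b\le B$ then only moduli $q\le R^2$ occur.

We insert this into Corollary \ref{Cor:Replace}. For fixed moduli $q_i$ and fixed values $u_i$ of the four independent variables $b_i\su$, we have to sum
\[
\frac{\sigma(n/m)}{m^2}\prod_i\kappa_R\Big(\log\frac{n_i}{u_i}\Big)\cdot\prod_ic_{q_i}(n_i-u_i)
\]
over $m$ and $n$. The second product has period at most $R^8$ in each variable, and the rest is smooth on the scale $X/R$. By Poisson summation we may replace the second product by its mean value, and the sum by an integral, with a total error $O(1/X)$. We expand the mean value using \eqref{Eq:Ramanujan}. In the integral we put $n=mz$, use \eqref{Eq:KappaR}, and integrate over $\log m$.

To record the result we need some notation. Let $\boldsymbol\psi=(\psi_1,\dots,\psi_4)$, where $\psi_i=(\chi_i,t_i)$ has conductor $q_i^*$, and let $\mathbf q=(q_1,\dots,q_4)$ with $q_i=q_i^*s_i$. Throughout, $\mathbf t$ lies on the hyperplane $t_1+t_2=t_3+t_4$, with the measure $d\mathbf t=(2\pi)^{-3}dt_2\,dt_3\,dt_4$. Put
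\[
q=[q_1,q_2,q_3,q_4],\qquad q^*=[q_1^*,q_2^*,q_3^*,q_4^*],\qquad s=q/q^*,
\]
and define
\begin{align*}
I(\mathbf t)&=\int_0^1\sigma(z)\,z^{it_2}(1+z)^{-it_3}(1-z)^{-it_4}\,dz,\\
J(\mathbf q,\boldsymbol\chi)&=\frac1{q^2}\sum_{m,n\bmod q}\pp G(n_i;\chi_i,q_i),\\
C_i&=\widetilde\kappa(t_i/R)\,\ex\Big(f(b_i\su)(b_i\su)^{-it_i}\,\overline{G(b_i\su;\chi_i,q_i)}\,\one_{q_i/(q_i,b_i\sa)\le R}\Big),\\
T_{\mathbf b}(\mathbf q,\boldsymbol\psi)&=J(\mathbf q,\boldsymbol\chi)\pp\frac{C_i}{\phi(q_i)}.
\end{align*}
We have shown that
\begin{equation}\label{Eq:Expansion}
S_{\mathbf b}(f)=\sum_{\mathbf q,\boldsymbol\chi}\int I(\mathbf t)\,T_{\mathbf b}(\mathbf q,\boldsymbol\psi)\,d\mathbf t+O(X^{-\ep}).
\end{equation}
We also let $T^0_{\mathbf b}$ be defined like $T_{\mathbf b}$, but with the factor $\widetilde\kappa(t_i/R)$ and the indicator function removed from each $C_i$.

\subsection{Bounding a single term}

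\begin{lemma}\label{Lem:Term}
We have $I(\mathbf t)\ll(1+\max_i|t_i|)^{-1/3}$, and if $b_1,\dots,b_4\le B$ then
\begin{align}
T_{\mathbf b}(\mathbf q,\boldsymbol\psi)&\ll q^{-2\gamma}s^{-9/5}\prod_i(s_i,b_i)\,\omega(\psi_i)^2,\label{Eq:Term}\\
T^0_{\mathbf b}(\mathbf q,\boldsymbol\psi)&\ll q^{-2\gamma}s^{-9/5}\prod_i(s_i,b_i).\label{Eq:Term0}
\end{align}
\end{lemma}

\begin{proof}
Consider the first three derivatives of the phase in $I(\mathbf t)$. Up to non-zero constant factors in the rows and columns, they are obtained from $(t_2,t_3,t_4)$ by applying the matrix of the first three powers of $\frac1z$, $\frac1{z+1}$ and $\frac1{z-1}$. This matrix is invertible. So the support of $\sigma$ is covered by $O(1)$ intervals, on each of which one of these derivatives has size $\gg\max_i|t_i|$. Van der Corput's lemma gives the bound for $I(\mathbf t)$.

Opening the Gauss sums, we see that $J=J(\mathbf q,\boldsymbol\chi)$ is the sum of $\pp\overline{\chi_i}(a_i)$ over the reduced fractions $\xi_i=a_i/q_i\in\mathbb Q/\mathbb Z$ for which
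\[
\xi_1=\xi_3+\xi_4\qquad\text{and}\qquad\xi_2=\xi_3-\xi_4.
\]
We count these quadruples one prime at a time. Let $e_1\le e_2\le e_3\le e_4$ be the exponents of $p$ in the $q_i$, in increasing order. If $p$ is odd then the $p$-parts of any two of the $\xi_i$ determine the others, as integer linear combinations. So there are no solutions unless $e_2=e_3=e_4$, and then there are at most $p^{e_1+e_2}=p^{e_1+e_2+e_3+e_4}/p^{2e_4}$. For $p=2$ we need $e_2\ge e_4-1$, and there are at most $2^{e_1+e_2+1}$ solutions. Therefore $J\ll q_1q_2q_3q_4/q^2$. Writing
\[
\Delta=\frac{q^4}{q_1^*q_2^*q_3^*q_4^*}\ge s^4\qquad\text{and}\qquad J'=|J|\prod_i\frac{\sqrt{q_i^*}}{q_i},
\]
we deduce that $J'\ll\Delta^{-1/2}$.

For a second bound we apply \eqref{Eq:vNq} with $(m,n)=(q\xi_3,q\xi_4)$. The function $g_1$ is then supported on a subgroup of order $q_3$, on which it is $\chi_3(a)\one_{(a,s_3)=1}$. The indicator is a combination of $s_3$ additive characters with $1$-bounded coefficients. So Lemma \ref{Lem:CharU3} gives $J\ll q^2s_3(q_3^*)^{-1/70}$. As $s_3\le\Delta$ and $q_3^*\ge q/\Delta$, this implies that $J'\ll\Delta^2q^{-1/70}$.

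The geometric mean of our two bounds, with weights $\frac{49}{50}$ and $\frac1{50}$, gives
\[
J'\ll\Delta^{-9/20}q^{-1/3500}\le s^{-9/5}q^{-1/3500}.
\]
Since $2\gamma=1/5000$, both \eqref{Eq:Term} and \eqref{Eq:Term0} now follow from Lemma \ref{Lem:Coefficient}.
\end{proof}

\subsection{The terms of large level}
We say that a term of \eqref{Eq:Expansion} has level $\max(q,|t_1|,\dots,|t_4|)$. The factors $(s_i,b_i)$ in \eqref{Eq:Term} could outweigh the saving $q^{-2\gamma}$, and Lemma \ref{Lem:Lists}(b) is there to prevent this.

\begin{lemma}\label{Lem:Tail}
If $\mathbf b$ is as in \eqref{Eq:b} then the terms of level greater than $R_0$ contribute $O(QR_0^{-\gamma})$ to \eqref{Eq:Expansion}.
\end{lemma}

\begin{proof}
The terms with some $|t_i|>R^2$ are negligible, and the others have level at most $R^8=X^{1/5000}$. Consider those whose level lies in $(U/2,U]$, where $U=2^hR_0$ and $h\ge1$. We claim that
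\begin{equation}\label{Eq:Claim}
\prod_i(s_i,b_i)\,\omega(\psi_i)\le Q\,(s,\Pi)\,U^{O(\ep)}.
\end{equation}
If $\lambda(\psi_i)<\frac78$ for some $i$, then the left-hand side is at most $B^4(\frac78)^{k/20}\le1$.

Suppose instead that $\lambda(\psi_i)\ge\frac78$ for all $i$, and let $i\ne i'$. By \eqref{Eq:Triangle} we have $|\ex\,\psi_i\overline{\psi_{i'}}(p_j)|\ge\frac12$ for at least $3k/5$ values of $j$. The primitive character that induces $\chi_i\overline{\chi_{i'}}$ agrees with it at all but at most $k$ primes of $\mathcal A_j$. Its conductor $d_{i,i'}$ is therefore the conductor of an exceptional character of level at most $2U$, and $(d_{i,i'},\Pi)\le(2U)^{20\ep}$ by Lemma \ref{Lem:Lists}(b). If $v_p(q_{i'}^*)>v_p(q_i^*)$ then $v_p(d_{i,i'})=v_p(q_{i'}^*)$. Hence
\[
s_i\ \Big|\ \frac{sq^*}{q_i^*}\ \Big|\ s\prod_{i'\ne i}d_{i,i'}.
\]
Since the $b_i'$ are pairwise coprime divisors of $\Pi$, we obtain
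\[
\prod_i(s_i,b_i)\le Q\,(s,\Pi)\prod_{i\ne i'}(d_{i,i'},\Pi),
\]
which proves \eqref{Eq:Claim}.

Given $\boldsymbol\chi$ and $s$, there are at most $\tau(q)^4\ll U^\ep$ choices for $\mathbf q$. So by Lemma \ref{Lem:Term}, \eqref{Eq:Claim} and \eqref{Eq:SumS}, our terms contribute
\[
\ll QU^{-2\gamma+O(\ep)}\sum_{\boldsymbol\chi}\int\prod_i\omega(\psi_i)\,d\mathbf t,
\]
where each $\psi_i$ has level at most $U$. We apply Lemma \ref{Lem:LargeValues}(a) first to the sum over $\chi_1$, with $\mathbf t$ fixed, and then to $\psi_2$, $\psi_3$ and $\psi_4$. This gives the bound $O(QU^{-\gamma})$, and we sum over $h$.
\end{proof}

\subsection{The terms of small level: Reduction to one character}
Now consider the terms of level at most $R_0$. The number of $(\mathbf q,\boldsymbol\chi)$, the measure of the range of $\mathbf t$, and the size of each term are all at most $R_0^{O(1)}$. The indicator function in $C_i$ equals $1$, and $\widetilde\kappa(t_i/R)=1+O(R_0/R)$. So we may replace $T_{\mathbf b}$ by $T_{\mathbf b}^0$, with an error $O(1/R_0)$.

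Since $b_i'$ is coprime to $q_i$, we have $G(b_i'n;\chi_i,q_i)=\chi_i(b_i')G(n;\chi_i,q_i)$. Therefore, with $\mathbf e=(1,Q,1,1)$,
\[
\ex_{\mathbf b}T^0_{\mathbf b}(\mathbf q,\boldsymbol\psi)=\Gamma(\boldsymbol\psi)\,T^0_{\mathbf e}(\mathbf q,\boldsymbol\psi),\qquad\text{where}\quad\Gamma(\boldsymbol\psi)=\prod_{j\le l}\ex\pp f(b_{j,i})\overline{\psi_i}(b_{j,i}).
\]
Define
\[
\beta_j(\psi)=\frac1K\sum_{b\in\mathcal B_j}f(b)\overline\psi(b)\qquad\text{and}\qquad\mathbb D(\psi)=\sum_{j\le l}\big(1-|\beta_j(\psi)|\big).
\]
Four independent choices from $\mathcal B_j$ are distinct with probability $1-O(1/K)$. So the $j$th factor of $\Gamma$ is $\pp\beta_j(\psi_i)+O(1/K)$, and its modulus is at most $(1+O(1/K))\exp(-\sum_i(1-|\beta_j(\psi_i)|))$. As $K=l^3$, it follows that
\begin{equation}\label{Eq:Gamma}
\Gamma(\boldsymbol\psi)=\prod_{j\le l}\pp\beta_j(\psi_i)+O(l^{-2})\qquad\text{and}\qquad\Gamma(\boldsymbol\psi)\ll\exp\Big(-\sum_i\mathbb D(\psi_i)\Big).
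\end{equation}

Let $\psi_0=(\chi_0,t_0)$ minimize $\mathbb D$ among the characters of level at most $R_0$. It depends on $f$ but not on $v$, and we take $\psi_0=(1,0)$ when $f=1$. For any $\psi=(\chi,t)$ of level at most $R_0$, \eqref{Eq:Triangle} and Lemma \ref{Lem:Lists}(a) give
\begin{equation}\label{Eq:Repulsion}
4\mathbb D(\psi)\ge2\mathbb D(\psi)+2\mathbb D(\psi_0)\gg\begin{cases}l&\text{if }\chi\ne\chi_0,\\ l\min(1,|t-t_0|^2)&\text{if }\chi=\chi_0.\end{cases}
\end{equation}
Since $l=(\log R_0)^2$, we may discard, with an error $O(1/R_0)$, all terms except those in which
\[
\chi_i=\chi_0\quad\text{and}\quad t_i\in\mathcal T:=[t_0-1,t_0+1]\cap[-R_0,R_0]\qquad\text{for all }i.
\]
For these we let
\[
\mathfrak S(\mathbf t)=\sum_{\mathbf q}T^0_{\mathbf e}(\mathbf q,\boldsymbol\psi),
\]
where the $q_i$ run over all multiples of the conductor of $\chi_0$. By \eqref{Eq:Term0} this series converges absolutely, and its terms with $q>R_0$ contribute $O(QR_0^{-\gamma})$. Combining this with \eqref{Eq:Expansion} and Lemma \ref{Lem:Tail}, and recalling that $Q\le\exp(w^2)$, we obtain
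\begin{equation}\label{Eq:OneCharacter}
\Lambda_v(f)=f(2)\int_{\mathbf t\in\mathcal T^4}I(\mathbf t)\,\Gamma(\boldsymbol\psi)\,\mathfrak S(\mathbf t)\,d\mathbf t+O(R_0^{-\gamma/2}).
\end{equation}

\subsection{The singular series}

\begin{lemma}\label{Lem:Singular}
Let $\mathfrak c=(W/\phi(W))^2$ and $\mathfrak m(t)=\ex f(\su)\su^{-it}$. Then
\[
\mathfrak S(\mathbf t)=\mathfrak c\Big(\one_{\chi_0=1}\,f(Q)Q^{-it_2}\pp\mathfrak m(t_i)+O\Big(\frac1L\Big)\Big).
\]
\end{lemma}

\begin{proof}
For a primitive character $\chi$ and $d\in\mathbb N$, let
\[
\mathcal K_{\chi,d}(n,u)=\ex_x\,\chi(x)c_d(n-xu),
\]
where $x$ is a uniformly random unit modulo a common multiple of $d$ and the conductor of $\chi$. This equals $G(n;\chi,d)\overline{G(u;\chi,d)}/\phi(d)$ if the conductor divides $d$, and it vanishes otherwise. Thus $T^0_{\mathbf e}(\mathbf q,\boldsymbol\psi)$ is the expectation of $\pp f(u_i)u_i^{-it_i}$ times
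\begin{equation}\label{Eq:Local}
\frac1{q^2}\sum_{m,n\bmod q}\pp\mathcal K_{\chi_0,q_i}(n_i,u_i),
\end{equation}
where $u_1,u_2/Q,u_3,u_4$ are independent copies of $\su$, and so are coprime to $W$.

Write $q_i=q_i^\flat q_i^\sharp$ and $\chi_0=\chi^\flat\chi^\sharp$, where $\flat$ refers to the primes dividing $W$ and $\sharp$ to the others. By the Chinese remainder theorem, \eqref{Eq:Local} is the product of a $\flat$-part and a $\sharp$-part. Let $M>1$ be a power of $W$ that is divisible by the conductor of $\chi^\flat$. Since $\sum_{d\mid M}c_d(n)=M\one_{M\mid n}$, the sum of the $\flat$-part over all $q_i^\flat\mid M$ is
\begin{multline*}
M^2\sum_{m,n\bmod M}\pp\ex_{x_i}\Big(\chi^\flat(x_i)\one_{n_i\equiv x_iu_i\bmod M}\Big)\\
=\frac{M^2}{\phi(M)^2}\,\overline{\chi^\flat}\Big(\frac{u_1(u_2/Q)}{u_3u_4}\Big)\,\ex_{x_1,x_2}\,\chi^\flat\Big(\frac{x_1x_2}{x_1^2-Q^2x_2^2}\Big).
\end{multline*}
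Here we used that $x_1\pm Qx_2$ is a unit modulo $M$, because every prime factor of $M$ divides $Q$. For the same reason, Hensel's lemma shows that $z\mapsto z/(1-Q^2z^2)$ permutes the units modulo $M$. So the last expression equals $\mathfrak c$ if $\chi^\flat=1$, and $0$ otherwise.

Letting $M\to\infty$, we deduce that $\mathfrak S(\mathbf t)$ is $\mathfrak c$ times the sum of $T^0_{\mathbf e}(\mathbf q,\boldsymbol\psi)$ over those $\mathbf q$ with $(q,W)=1$. (This sum is empty if $\chi^\flat\ne1$.) The term $q=1$ is present only when $\chi_0=1$, and equals $f(Q)Q^{-it_2}\pp\mathfrak m(t_i)$. All the other terms have $q>w$ and $(s_2,Q)=1$, so by \eqref{Eq:Term0} they contribute $O(w^{-\gamma})=O(1/L)$.
\end{proof}

\subsection{The main term: Proof of Proposition \ref{Pro:Main}}
Let $\delta=\max_i|t_i-t_0|$. By \eqref{Eq:Gamma} and \eqref{Eq:Repulsion}, in the range of integration of \eqref{Eq:OneCharacter} we have $\Gamma(\boldsymbol\psi)\ll\exp(-cl\delta^2)$ for some constant $c>0$. Hence
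\[
\int|\Gamma(\boldsymbol\psi)|\,d\mathbf t\ll l^{-3/2}\qquad\text{and}\qquad\int\delta\,|\Gamma(\boldsymbol\psi)|\,d\mathbf t\ll l^{-2}.
\]
By the definition of $\sigma$ we have $I(t_0,t_0,t_0,t_0)=2^{-it_0}\widetilde\kappa(t_0)$. Since $2Q=W^v$ and $\log Q\le w^2$, it follows that
\[
f(2Q)Q^{-it_2}I(\mathbf t)=\widetilde\kappa(t_0)z_f^v+O(w^2\delta),\qquad\text{where}\quad z_f:=f(W)W^{-it_0}.
\]
We insert this and Lemma \ref{Lem:Singular} into \eqref{Eq:OneCharacter}, and then use the first part of \eqref{Eq:Gamma}. As $w^2l^{-2}\le l^{-3/2}/L$, we arrive at
\[
\Lambda_v(f)=\mathfrak c\Big(\widetilde\kappa(t_0)z_f^v\int\pp V(t_i)\,d\mathbf t+O\Big(\frac{l^{-3/2}}L\Big)\Big),
\]
where
\[
V(t)=\one_{\chi_0=1}\one_{t\in\mathcal T}\,\mathfrak m(t)\prod_{j\le l}\beta_j(\chi_0,t).
\]
The function $V$ does not depend on $v$. The integral equals $(2\pi)^{-3}\|V*V\|_2^2$, so it is non-negative, and it is $O(l^{-3/2})$ by \eqref{Eq:Repulsion}. Since $0\le\widetilde\kappa\le1$, the first assertion of the proposition holds with
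\[
\alpha_f=(2\pi)^{-3}l^{3/2}\,\widetilde\kappa(t_0)\|V*V\|_2^2.
\]

Finally let $f=1$, so that $t_0=0$ and $z_f=1$. For $|t|\le1$ we then have $V(t)=\ex\,e^{-it\Theta}$, where $\Theta$ is the sum of $\log\su$ and the logarithms of independent random members of $\mathcal B_1,\dots,\mathcal B_l$. The variance of $\Theta$ is at most $l+1$. So if $\Theta_0$ is its mean, then $\re(e^{it\Theta_0}V(t))\ge\frac12$ for $|t|\le\eta:=(l+1)^{-1/2}$. The Fourier transform of $e^{it\Theta_0}\one_{|t|\le\eta}$ has $L^{4/3}$-norm $O(\eta^{1/4})$, while that of $V$ has $L^4$-norm $\asymp\|V*V\|_2^{1/2}$. By Parseval's identity and H\"older's inequality,
\[
\eta\le\Big|\int_{-\eta}^{\eta}e^{it\Theta_0}V(t)\,dt\Big|\ll\eta^{1/4}\|V*V\|_2^{1/2}.
\]
Thus $\|V*V\|_2^2\gg\eta^3$, that is, $\alpha_f\gg1$. This proves Proposition \ref{Pro:Main}, and with it Theorems \ref{Thm:Main}, \ref{Thm:Density} and \ref{Thm:Positive}. \qed

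\end{document}
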